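\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\bfC}{\mathbb{C}}
\newcommand{\bfP}{\mathbb{P}}
\newcommand{\bfR}{\mathbb{R}}
\newcommand{\bM}{\bar{M}}
\newcommand{\bpartial}{\bar{\partial}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tphi}{\tilde{\varphi}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\fRe}{\operatorname{Re}}
\newcommand{\fIm}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Convex Neighborhoods and Universality]
{Monge-Amp\`ere Singularities along \\ Totally Real Submanifolds, \\
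Convex Neighborhoods and Universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the singularity of the extremal solution of the homogeneous
complex Monge-Amp\`ere equation along a totally real submanifold $X$ of a
Hermitian manifold, with no assumption of analyticity or convexity. To first
order the solution is the support function of an open, fibrewise convex domain
in $T^*X$, and its Monge-Amp\`ere measure on $X$ is the projection of the
Liouville measure of that domain. We give two applications. Every closed
Lagrangian submanifold of a compact K\"ahler manifold has a fibrewise convex
Weinstein neighborhood of full measure. The M\'at\'e-Nevai-Totik asymptotics
of Christoffel functions and Lubinsky's bulk universality theorem hold in
several variables, on every regular compact set in $\bfR^n$ and on totally real
submanifolds of projective manifolds.

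{\bf Mathematics Subject Classification (2020).} 32W20, 32U35, 32V40, 42C05,
53D12.
\end{abstract}

\maketitle

\section{Introduction}
\label{I}

This paper has two aims, and the second rests on the first. We describe the
singularity which a solution of the homogeneous complex Monge-Amp\`ere
({\em HCMA}) equation develops along a totally real submanifold. It is encoded
in a fibrewise convex domain of the cotangent bundle. We then show that this
domain controls both the symplectic geometry around the submanifold and the
asymptotics of orthogonal polynomials on it.

Let $(M^n, \omega)$ be a compact connected Hermitian manifold, possibly with
boundary, and $\bM = M \cup \partial M$. We write $d^c v = - dv \circ J$, so
that $dd^c = 2 i \partial \bpartial$, and $\omega_v = \omega + dd^c v$. Let
$K \subset \bM$ be a compact set containing $\partial M$, and
$\varphi \in C^0(K)$. Denote by $\cF$ the family of upper semicontinuous
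functions $v$ on $\bM$ which are $\omega$-plurisubharmonic ($\omega$-psh) in
$M$ and satisfy $v \leq \varphi$ on $K$. We study the extremal function
\begin{equation}
\label{I10}
 u = \sup \{v : v \in \cF\}.
\end{equation}
As usual, $(K, \varphi)$ is called {\em regular} if $u$ is finite and
continuous. Then $u \in \cF$ and
\begin{equation}
\label{I20}
 \omega_u^n = 0 \;\; \mbox{in $M \setminus K$}.
\end{equation}

Throughout the paper $X \subset M$ is a relatively open subset of $K$ which is
a $C^3$ totally real submanifold of dimension $n$, and $\varphi|_X$ is $C^2$.
No smoothness is required of the rest of $K$. The {\em bulk} $X_0$ is the open
set of points of $X$ near which
\begin{equation}
\label{I30}
 u \geq \psi + c \, \dist (\cdot, X)
\end{equation}
for some $c > 0$ and some local $C^2$ extension $\psi$ of $\varphi|_X$.

\begin{theorem}
\label{th1}
Let $(K, \varphi)$ be regular.

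{\rm (a)} There is a continuous function $H$ on $TX_0$, convex and positively
homogeneous of degree one on each fibre, such that
\begin{equation}
\label{I40}
 u (\exp_x Jv) = \varphi (x) + H (x, v) + o (|v|), \;\;
 v \in T_x X, \; v \to 0,
\end{equation}
locally uniformly in $x \in X_0$. Each $H(x, \cdot)$ is the support function
of a nonempty bounded open convex set $P_x \subset T_x^* X$.

{\rm (b)} The measure $\omega_u^n$ vanishes on $X \setminus X_0$, and
\begin{equation}
\label{I50}
 \frac{1}{n!} \, \omega_u^n = \vol (P_x) \, dx \;\; \mbox{on $X_0$}.
\end{equation}
\end{theorem}

The union $\cP = \bigcup_{x \in X_0} P_x$ is open in $T^*X$. In \eqref{I50}
the volume is taken in the coordinates dual to $x$, so the right hand side is
the push-forward of the Liouville measure of $\cP$ under $\pi : T^*X \to X$.
One has $X_0 = X$ if there is a strict subsolution, that is, a function
$\underline{u} \in \cF \cap C^2 (\bM)$ with $\omega_{\underline{u}} > 0$ and
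$\underline{u} = \varphi$ on $X$.

In the real analytic category, Guillemin and Stenzel~\cite{GS} and Lempert and
Sz\H{o}ke~\cite{LS} related Riemannian metrics on $X$ to solutions of the HCMA
equation in a small tube around $X$, and identified the tube symplectically
with a disc bundle in $T^*X$. Duchamp and Kalka~\cite{DK} showed that a
solution which is smooth on the blow-up of $X$ induces a Finsler metric. For
$X$ of class $C^3$, Guan and Li~\cite{GL} constructed Lipschitz solutions in a
tube, as an application of their work on the Dirichlet problem in Hermitian
manifolds. Their problem corresponds to $K = X \cup \partial M$. In another
classical case $K \subset \bfR^n \subset \bfP^n$, and \eqref{I10} gives the
Siciak-Zahariuta function $V_K$. There \eqref{I50} is due to Bedford and
Taylor~\cite{BT86} for symmetric convex bodies. Burns, Levenberg, Ma'u and
R\'ev\'esz~\cite{BLMR} obtained $H$ and \eqref{I50} for all convex bodies by
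means of extremal ellipses; for general sets see the inequalities of
Baran~\cite{Baran}. Theorem~\ref{th1} uses no foliation, and allows $u$ to
detach from $\varphi$ along a free boundary.

Our first application is a global form of the symplectic description of tubes.
By Weinstein's theorem~\cite{Weinstein}, a sufficiently small neighborhood of a
Lagrangian submanifold is standard. In a K\"ahler manifold the neighborhood can
be enlarged until it fills all the volume, while its fibres remain convex.

\begin{theorem}
\label{th2}
Let $(M, \omega)$ be a compact K\"ahler manifold without boundary and $X$ a
smooth closed Lagrangian submanifold. Let $\cP \subset T^*X$ be the bounded,
open, fibrewise convex neighborhood of the zero section given by
Theorem~\ref{th1} for $K = X$, $\varphi = 0$. Then there is a symplectic
embedding
\[ e : (\cP, - d \lambda) \to (M, \omega), \;\;\;
   \lambda = \sum \xi_j \, dx_j, \]
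which is the identity on $X$ and whose image has full measure in $M$. The same
is true for every smooth closed totally real submanifold of dimension $n$, with
$- d\lambda$ replaced by $\pi^* (\omega|_X) - d \lambda$.
\end{theorem}

Familiar instances are the open orbit of a toric manifold and the complement of
the quadric $\sum z_j^2 = 0$ in $\bfP^n$, viewed as a neighborhood of
$\bfR \bfP^n$; compare Biran~\cite{Biran}. The closest general results we know
are those of Kaveh~\cite{Kaveh} and Witt Nystr\"om~\cite{WN}, who fill
projective manifolds by toric domains associated with Okounkov bodies. In
Theorem~\ref{th2} both the submanifold and the K\"ahler class are arbitrary.

The second application concerns orthogonal polynomials. On the real line,
M\'at\'e, Nevai and Totik~\cite{MNT} and Totik~\cite{Totik00} found the
pointwise asymptotics of Christoffel functions under a local Szeg\H{o}
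condition. Lubinsky~\cite{Lub09} proved that the rescaled Christoffel-Darboux
kernel of a general measure tends to the sine kernel; see also \cite{Simon},
\cite{Totik09}. In several variables, Berman, Boucksom and Witt
Nystr\"om~\cite{BBWN} proved weak convergence of Bergman measures to the
equilibrium measure. On real submanifolds the order of growth of the kernel was
found by Berman and Ortega-Cerd\`a~\cite{BO} and Marinescu and Vu~\cite{MV}. To
our knowledge, pointwise limits and universality on real sets have been
available only where an explicit model kernel exists, as for balls, cubes and
simplices; see Kro\'o and Lubinsky~\cite{KL}.

Suppose that $\partial M = \emptyset$ and that $\omega$ is the curvature form
of a Hermitian line bundle $L$. Thus $\omega = dd^c \varphi_0$ whenever
$\mathbf{e}$ is a local holomorphic frame with
$|\mathbf{e}| = e^{-\varphi_0}$. Let $\mu$ be a finite positive measure on $K$
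and set $\|s\|^2 = \int_K |s|^2 e^{-2k\varphi} d\mu$ for $s \in H^0 (M, L^k)$.
We assume the {\em Bernstein-Markov} property
\begin{equation}
\label{I60}
 \sup_K |s| e^{-k\varphi} \leq e^{k \epsilon_k} \|s\|, \;\;
 s \in H^0 (M, L^k), \;\; \mbox{where $0 \leq \epsilon_k \to 0$}.
\end{equation}

Given $p \in X$, take holomorphic coordinates $z = x + iy$ centered at $p$ with
$T_p X = \bfR^n$. Use $x$ as a coordinate on $X$ and write
$\mu = m \, dx + \mu_{\rm sing}$. We call $p$ a {\em Szeg\H{o} point} if
$m (p) > 0$ and, as $r \to 0$,
\begin{equation}
\label{I70}
 |\mu - m(p) \, dx| (X \cap B_r) = o (r^n), \;\;\;
 \int_{X \cap B_r} \log^+ \frac{1}{m} \, dx = O (r^n).
\end{equation}
This holds wherever $\mu$ has a continuous positive density, and almost
everywhere on an open set where $\log m$ is locally integrable. Choose the
frame so that
\begin{equation}
\label{I80}
 \varphi_0 (z) = - \varphi (p) - d\varphi_p (x) + O (|z|^2).
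\end{equation}
For an orthonormal basis $s_j = f_j \mathbf{e}^k$ of $H^0 (M, L^k)$ let
\[ K_k (z, z') = \sum f_j (z) \overline{f_j (z')}, \;\;\;
   \rho_k = \sum |s_j|^2 e^{-2k\varphi}. \]

\begin{theorem}
\label{th3}
Let $(K, \varphi)$ be regular and let $\mu$ satisfy \eqref{I60}. At every
Szeg\H{o} point $p \in X_0$,
\begin{equation}
\label{I90}
 \lim_{k \to \infty} \frac{m(p)}{k^n} K_k \Big(\frac{z}{k}, \frac{z'}{k}\Big)
  = \frac{1}{(2\pi)^n} \int_{P_p} e^{- i \xi \cdot (z - \bar{z}')} d\xi
\end{equation}
locally uniformly in $z, z' \in \bfC^n$. In particular
$(2\pi/k)^n m(p) \rho_k (p) \to \vol (P_p)$. The latter convergence is locally
uniform on any open subset of $X_0$ where $\mu$ has a continuous positive
density.
\end{theorem}

We state the classical case separately.

\begin{corollary}
\label{cor}
Let $K \subset \bfR^n$ be compact with $V_K$ continuous. Then
\[ H (x, y) = \lim_{t \to 0^+} t^{-1} V_K (x + ity) \]
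exists for $x$ in the interior of $K$, and is a norm in $y$ depending
continuously on $x$. Let $P_x$ be the unit ball of the dual norm. Let $\mu$ be
a Bernstein-Markov measure on $K$, and $K_k$ the reproducing kernel of the
polynomials of degree at most $k$ in $L^2 (\mu)$. At every interior Szeg\H{o}
point $x$,
\[ \lim_{k \to \infty} \frac{m(x)}{k^n}
   K_k \Big(x + \frac{a}{k}, x + \frac{b}{k}\Big)
   = \frac{1}{(2\pi)^n} \int_{P_x} e^{i \xi \cdot (a - b)} d\xi \]
locally uniformly in $a, b \in \bfR^n$.
\end{corollary}

For $K = [-1, 1]$ one has $H = |y| / \sqrt{1 - x^2}$ and recovers the sine
kernel. Our results concern the first order behavior of $u$ along $X$. We do
not address the question, raised in \cite{GL}, of $C^{1,1}$ regularity away
from $X$, nor the asymptotics of $K_k$ at the edge of the bulk.

Section~\ref{P} fixes coordinates and constructs upper barriers.
Section~\ref{E} contains the main step, which shows that $u$ is almost
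invariant under real affine motions and hence almost convex in the normal
variables. The proof of Theorem~\ref{th1} is finished in Section~\ref{M}, and
Theorem~\ref{th2} is proved in Section~\ref{S}. In Section~\ref{H} we estimate
holomorphic sections at scale $1/k$, and in Section~\ref{U} we deduce
Theorem~\ref{th3} and Corollary~\ref{cor}.

\section{Preliminaries}
\label{P}

A function $f$ is {\em quasi-psh} if locally $f + C|z|^2$ is psh for some $C$.
We use the following standard facts. For the first three, see \cite{BT82} and,
when $\omega$ is not closed, \cite{KN}, \cite{GLu}. The fourth is in \cite{BK}.

\begin{itemize}
\item[(P1)] For bounded $\omega$-psh $v$, the measure $\omega_v^n$ is weakly
continuous under locally uniform convergence of $v$ and smooth convergence of
$\omega \geq 0$.
\item[(P2)] If $v_1 \leq v_2$ are bounded and $\omega$-psh, then
$\omega_{v_1}^n \leq \omega_{v_2}^n$ on the set $\{v_1 = v_2\}$.
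\item[(P3)] If the envelope \eqref{I10} belongs to $\cF$, then $\omega_u^n$ is
carried by the contact set $\{x \in K : u(x) = \varphi(x)\}$.
\item[(P4)] If $\partial M = \emptyset$, every $\omega$-psh function is a
decreasing limit of smooth functions $v$ with $\omega_v > 0$.
\end{itemize}

For a smooth convex function $\Phi (y)$ one has
$(dd^c \Phi)^n = n! \det D^2 \Phi \, dx \, dy$. By approximation, if $H$ is the
support function of a bounded convex set $P \subset \bfR^n$, then
\begin{equation}
\label{P10}
 (dd^c H (y))^n = n! \vol (P) \, dx \;\; \mbox{as a measure carried by
 $\bfR^n \subset \bfC^n$}.
\end{equation}

Fix $p \in X$ and holomorphic coordinates $z = x + iy$ centered at $p$ with
$T_p X = \bfR^n$. We work in a ball where $K = X = \{y = g(x)\}$, with
$g(0) = 0$ and $Dg (0) = 0$. For small $a \in \bfR^n$ put $p_a = a + i g(a)$
and
\[ \tau_a (z) = p_a + (I + i Dg (a)) z. \]
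This complex affine map takes $\bfR^n$ to the tangent plane of $X$ at $p_a$.
Hence $\tau_a^{-1}$ is a coordinate system of the same kind at $p_a$, with
bounds uniform in $a$. The map
\[ Z (a, \eta) = \tau_a (i \eta) = a - Dg (a) \eta + i (g (a) + \eta),
   \;\; a, \eta \in \bfR^n, \]
is a $C^2$ diffeomorphism near the origin. If $Z (a, \eta) = x + iy$, then
\begin{equation}
\label{P20}
 |a| \leq 2 |x|, \;\; |a - x| \leq C |z|^2, \;\; |\eta - y| \leq C |x|^2.
\end{equation}
We regard $\eta$ as a function of $z$ and set
\[ \sigma = |\eta|, \;\;\; \tphi (Z (a, \eta)) = \varphi (p_a), \;\;\;
   w = u - \tphi. \]
Then $\sigma$ is comparable to the distance to $X$, and $\sigma^2$ is strictly
psh near $p$. For any smooth $\chi \geq 0$ the function
$\chi \sigma = \sup_{|\xi| = 1} \chi \, \xi \cdot \eta$ is quasi-psh, being a
supremum of functions with uniformly bounded Hessians. In particular, if
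$\underline{u}$ is a strict subsolution and $\chi$ a cutoff function, then
$\underline{u} + c \chi \sigma \in \cF$ for small $c > 0$, and so $X_0 = X$.

The case $\beta = 0$ of the next lemma is essentially the Lipschitz estimate
of Sadullaev and Zeriahi~\cite{SZ}. The barrier $\sigma - N \sigma^2$ is of the
type used in \cite{GL}.

\begin{lemma}
\label{barrier}
Let $0 < \theta < 1$. For every sufficiently small $r$ there is a constant $C$
with the following property. Suppose that $V$ is psh near $\bar{B}_r$,
$V \leq \gamma$ on $\bar{B}_r$ and $V \leq \alpha + \beta |z|^{\theta}$ on
$X \cap B_r$, where $\alpha, \beta \geq 0$ and $\gamma > 0$. Then
\[ V \leq \alpha + C \beta |z|^{\theta} + C \gamma (\sigma + |z|^2)
   \;\; \mbox{in $B_r$}. \]
\end{lemma}

\begin{proof}
The real linear map $e \mapsto (d\eta (e), d\eta (Je))$ is an isomorphism of
$\bfR^{2n}$ at the origin, hence nearby. So at each $z \notin X$ there is a
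vector $e$ with $|e| \leq C$, $d\eta (e) = 0$ and $d\eta (Je) = \eta / |\eta|$.
Let $\Delta_e b = D^2 b (e, e) + D^2 b (Je, Je)$ be the Laplacian along the
complex line through $z$ spanned by $e$. The Hessian of the Euclidean norm
vanishes in the radial direction, so at $z$
\[ d\sigma (e) = 0, \;\; d\sigma (Je) = 1, \;\; |\Delta_e \sigma| \leq C. \]
Put $b_1 = \sigma - N \sigma^2 + |z|^2$ and $b_2 = E^{\theta}$, where
$E = |z| + A \sigma$ and $A$ is large. Then
\[ \Delta_e b_1 \leq C - N (2 - C \sigma), \]
\[ \Delta_e b_2 \leq \theta E^{\theta - 2}
   \big[ C A (1 + A |z|) - (1 - \theta) (A - C)^2 \big]. \]
Fix $N$ and $A$ large, and then $r$ small. Both expressions are then negative
in $B_r \setminus X$, and $b_1 \geq |z|^2$. The upper semicontinuous function
$V - \alpha - \beta b_2 - \gamma r^{-2} b_1$ is nonpositive on $X$ and on
$\partial B_r$. Near any other point it is strictly subharmonic, or identically
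$-\infty$, along a complex line, so it has no positive maximum.
\end{proof}

\begin{lemma}
\label{regular}
{\rm (a)} If $(K, \varphi)$ is regular, then $w \leq C \sigma$ near $p$.

{\rm (b)} Let $\partial M = \emptyset$. If $u$ is bounded and its upper
semicontinuous regularization satisfies $u^* \leq \varphi$ on $K$, then
$(K, \varphi)$ is regular. This is the case when $K = X$.
\end{lemma}

\begin{proof}
Let $v \in \cF$ and $\gamma = 1 + \sup v^+$. For a fixed large $A$, the
function $v - \tphi + A \sigma^2$ is psh near $p$ and nonpositive on $X$.
Lemma~\ref{barrier} gives
\begin{equation}
\label{P30}
 v \leq \tphi + C \gamma (\sigma + |z|^2) \;\; \mbox{in $B_r$}.
\end{equation}
Taking $v = u$ we get $w (Z (0, \eta)) \leq C |\eta|$. The same estimate in the
coordinates $\tau_a^{-1}$ proves (a).

In (b) we have $u^* \in \cF$, so $u = u^*$. By (P4) and Dini's argument, $u$ is
also the supremum of the smooth members of $\cF$, so it is lower
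semicontinuous. Finally let $K = X$. By \eqref{P30}, $v \leq C + \gamma/2$ on a
fixed small ball $B$. By compactness of normalized $\omega$-psh functions,
$\sup_M v \leq \sup_B v + C$. Thus $\gamma$ is bounded independently of $v$,
and \eqref{P30} yields $u^* (p) \leq \varphi (p)$.
\end{proof}

\section{Estimates near the totally real submanifold}
\label{E}

From now on $(K, \varphi)$ is regular. The definition of $u$ gives a comparison
principle: if $q$ is $\omega$-psh near $\bar{B}_r$, then
\begin{equation}
\label{E10}
 q \leq \varphi \mbox{ on } X \cap B_r, \;\;
 q \leq u \mbox{ on } \partial B_r
 \;\; \Longrightarrow \;\; q \leq u \mbox{ in } B_r.
\end{equation}
Indeed $\max \{q, u\}$, extended by $u$ outside $B_r$, belongs to $\cF$.

Comparing an envelope with its translates is a classical device; see
\cite{BT76}. It normally produces an additive error, which would hide a
quantity of size $|\eta|$. The next lemma has no such error.

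\begin{lemma}
\label{move}
Let $f$ be quasi-psh near $p$ with $f \leq w - c \sigma$ for some $c > 0$.
There is $\delta > 0$ such that
\[ f (Z (b, G \eta)) \leq w (Z (a, \eta)) \]
for all $a, b, \eta \in \bfR^n$ and real matrices $G$ with
$|a|, |b|, |\eta|, \|G - I\| < \delta$.
\end{lemma}

\begin{proof}
Let $S = \tau_b \circ G \circ \tau_a^{-1}$, a complex affine map. Write
$\tau_a^{-1} (z) = x' + i y'$ and consider
\[ q = \tphi + f \circ S + A (2 |y'|^2 - |x'|^2). \]
The last bracket is strictly psh, so $q$ is $\omega$-psh near $p$ for large
$A$. If $z \in X$, then $|y'| \leq C |x'|^2$. Since $\tau_b (G x')$ lies in the
tangent plane of $X$ at $p_b$, we get $\sigma (Sz) \leq C |x'|^2$. By
Lemma~\ref{regular}(a), $f (Sz) \leq C |x'|^2$. Hence $q \leq \varphi$ on $X$
near $p$ for large $A$. We fix $A$ so that both properties hold in a fixed
neighborhood of $p$, for all $(a, b, G)$ close to $(0, 0, I)$.

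By \eqref{P20}, $|y|^2 \leq 2 \sigma^2 + C |z|^4$. So we can fix $r$ small
enough that $3 A |y|^2 \leq c \sigma + A r^2 / 2$ on $\bar{B}_r$. Now
\[ q \leq \tphi + (w - c \sigma) \circ S + A (2 |y'|^2 - |x'|^2), \]
and the right hand side is continuous in $(z, a, b, G)$. For
$(a, b, G) = (0, 0, I)$ and $|z| = r$ it equals
\[ u - c \sigma + A (3 |y|^2 - r^2) \leq u - A r^2 / 2. \]
Therefore $q < u$ on $\partial B_r$ when $\delta$ is small, and $q \leq u$ in
$B_r$ by \eqref{E10}. At $z = Z (a, \eta)$ we have $x' = 0$ and
$Sz = Z (b, G \eta)$, which proves the lemma.
\end{proof}

\begin{lemma}
\label{convex}
Assume in addition that $f (p) = 0$. Then there is a convex function $\Phi$
near $0 \in \bfR^n$ with $\Phi (0) = 0$ such that, for all small $a$ and
$\eta$,
\begin{equation}
\label{E20}
 f (Z (0, \eta)) \leq \Phi (\eta) \leq w (Z (a, \eta)) - \frac{c}{4} |\eta|.
\end{equation}
In particular $p \in X_0$.
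\end{lemma}

\begin{proof}
Let $\delta < 1/4$ be given by Lemma~\ref{move} for the quasi-psh function
$f + c \sigma / 2$. By Lemma~\ref{regular}(a) and \eqref{P20},
$f \leq C_1 (|y| + |x|^2)$. For $A \geq 2 C_1$ large, the function
$F = f + A (2 |y|^2 - |x|^2)$ is psh near $p$, and
\begin{equation}
\label{E30}
 F \leq 2 C_1 |y| - \frac{A}{2} |x|^2 \;\;
 \mbox{for $|y| \leq C_1 / (2A)$}.
\end{equation}
Fix a small $r$ and let $\kappa = A r^2 / 16$. If $r'$ is small, then
$F < - \kappa$ for $r/2 \leq |x| \leq r$ and $|y| < r'$. So
$\max \{F, - \kappa\}$ extends by the constant $- \kappa$ to a psh function
$\tilde{F}$ on the tube $\{|y| < r'\}$. Set
\[ \Phi (y) = \max_{x \in \bfR^n} \tilde{F} (x + iy). \]
As a function on the tube, $\Phi$ is upper semicontinuous and is the supremum
of the real translates of $\tilde{F}$. It is therefore psh and independent of
$x$, hence convex. Clearly $\Phi (0) = 0$ and
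$\Phi (y) \geq f (iy) = f (Z (0, y))$.

By \eqref{E30}, $\Phi (y) \leq 2 C_1 |y|$, and by convexity
$\Phi (y) \geq - \Phi (-y) \geq - 2 C_1 |y|$. Thus for small $y \neq 0$ we have
$\Phi (y) = F (x + iy)$ at a point with $A |x|^2 \leq 8 C_1 |y|$. Write
$x + iy = Z (b, \eta')$. From \eqref{P20}, $b \to 0$ as $y \to 0$, and
$|\eta' - y| \leq C |y| / A$. If $A$ was chosen with $C / A < \delta$, then
$\eta' = G y$ for a matrix with $\|G - I\| < \delta$. Lemma~\ref{move} now
gives
\[ \Phi (y) \leq f (Z (b, Gy)) + 2 A |y|^2
   \leq w (Z (a, y)) - \frac{c}{2} |Gy| + 2 A |y|^2, \]
and \eqref{E20} follows. Finally, if $\xi$ is a subgradient of $\Phi$ at $0$,
then \eqref{I30} holds with $\psi = \tphi + \xi \cdot \eta$.
\end{proof}

\begin{proposition}
\label{expansion}
Let $p \in X_0$. There is a nonempty bounded open convex set
$P \subset \bfR^n$, with support function $H$, such that for every
$\epsilon > 0$
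\begin{equation}
\label{E40}
 |w (Z (a, \eta)) - H (\eta)| \leq \epsilon |\eta|
\end{equation}
for all $(a, \eta)$ in a neighborhood of the origin.
\end{proposition}

\begin{proof}
In \eqref{I30}, $\psi - \tphi$ vanishes on $X$, so it equals
$\xi \cdot \eta + O (|z| |\eta|)$ for some $\xi \in \bfR^n$. With
Lemma~\ref{regular}(a) this gives
\begin{equation}
\label{E50}
 c \sigma \leq w - \xi \cdot \eta \leq C \sigma
\end{equation}
near $p$, for some $c > 0$. For $0 < \epsilon < 1$ let
$f = (1 - \epsilon) w + \epsilon \, \xi \cdot \eta$. This function is
quasi-psh, $f (p) = 0$, and
\[ w - C \epsilon \sigma \leq f \leq w - c \epsilon \sigma. \]
Let $\Phi_{\epsilon}$ be given by Lemma~\ref{convex}. Using also
Lemma~\ref{move}, with the base points $a$ and $0$ and with $G = I$, we obtain
for small $(a, \eta)$
\[ \begin{aligned}
 \Phi_{\epsilon} (\eta) \leq w (Z (a, \eta))
  & \leq f (Z (a, \eta)) + C \epsilon |\eta|
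    \leq w (Z (0, \eta)) + C \epsilon |\eta| \\
  & \leq f (Z (0, \eta)) + 2 C \epsilon |\eta|
    \leq \Phi_{\epsilon} (\eta) + 2 C \epsilon |\eta|.
 \end{aligned} \]
By convexity $\Phi_{\epsilon} (\eta) = H_{\epsilon} (\eta) + o (|\eta|)$, where
$H_{\epsilon}$ is convex and positively homogeneous. The inequalities above
imply
$|H_{\epsilon} - H_{\epsilon'}| \leq 2 C (\epsilon + \epsilon') |\eta|$. Hence
$H_{\epsilon}$ converges as $\epsilon \to 0$, and the limit $H$ satisfies
\eqref{E40}. By \eqref{E50}, $H$ is the support function of a compact convex
set which contains a ball about $\xi$. We let $P$ be its interior.
\end{proof}

\section{The Monge-Amp\`ere measure}
\label{M}

\begin{proof}[Proof of Theorem~\ref{th1}]
(a) Let $p \in X_0$. By \eqref{E40} and \eqref{P20},
\begin{equation}
\label{M10}
 u (z) = \varphi (p) + d \varphi_p (x) + H (y) + o (|z|).
\end{equation}
So $H (v)$ is the one-sided derivative of $u$ along any $C^1$ curve leaving $p$
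with velocity $Jv$. It is independent of the coordinates, and we denote it by
$H (p, v)$. At a nearby point,
$H (p_a, \eta) = \lim_{t \to 0^+} t^{-1} w (Z (a, t \eta))$. Thus \eqref{E40}
gives $|H (p_a, \eta) - H (p, \eta)| \leq \epsilon |\eta|$ for small $a$, and
$H$ is continuous. If $v \in T_{p_a} X$ has components $\eta$, then
$\exp_{p_a} Jv = Z (a', \eta')$ with $|a' - a| + |\eta' - \eta| \leq C |v|^2$.
Therefore \eqref{E40} and a covering argument give \eqref{I40}, locally
uniformly.

(b) Let $\delta_r (z) = r z$ and
$u_r (z) = r^{-1} (u (rz) - \varphi (p)) - d \varphi_p (x)$. By \eqref{M10},
$u_r \to H (y)$ locally uniformly as $r \to 0$, while
$r^{-1} \delta_r^* \omega \to 0$ smoothly. From (P1) and \eqref{P10},
\begin{equation}
\label{M20}
 r^{-n} \delta_r^* \omega_u^n = (r^{-1} \delta_r^* \omega + dd^c u_r)^n
  \to n! \vol (P_p) \, dx.
\end{equation}
Near $p$ the measure $\omega_u^n$ is carried by $X$. By \eqref{M20}, its
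derivative with respect to $dx$ exists at {\em every} point of $X_0$ and equals
$n! \vol (P_x)$. A Radon measure with everywhere finite derivative is
absolutely continuous, so \eqref{I50} holds.

It remains to show that $X \setminus X_0$ has no mass. For $0 < t < 1$ let
$u^t$ be the envelope \eqref{I10} formed with $t \omega$ in place of $\omega$.
Then
\[ t u + (1 - t) \min_K \varphi \leq u^t \leq u. \]
Since $u$ is continuous, $(u^t)^* \leq u \leq \varphi$ on $K$. So
$u^t = (u^t)^*$ is $t\omega$-psh, and $u^t \to u$ uniformly as $t \to 1$. Let
$K^t = \{x \in K : u^t (x) = \varphi (x)\}$.

We claim that $K^t \cap X \subset X_0$. Let $p \in K^t \cap X$ and let $\chi$
be a cutoff function in the coordinate ball, equal to $1$ near $p$. For small
$c > 0$ we have $dd^c (c \chi \sigma) \geq - (1 - t) \omega$, so
$u^t + c \chi \sigma \in \cF$. Thus $f = u^t - \tphi$ satisfies
$f \leq w - c \sigma$ near $p$ and $f (p) = 0$. The claim follows from
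Lemma~\ref{convex}.

By (P3) the measure $(t \omega + dd^c u^t)^n$ is carried by $K^t$, where
$u^t = u$. By (P2),
\[ (t \omega + dd^c u^t)^n \leq 1_{K^t} \, \omega_{u^t}^n
   \leq 1_{K^t} \, \omega_u^n. \]
On an open set $O \subset M$ with $O \cap K = X$, the right hand side is at
most $1_{X_0} \omega_u^n$. Letting $t \to 1$ and using (P1), we find
$\omega_u^n \leq 1_{X_0} \omega_u^n$ on $O$.
\end{proof}

\section{Proof of Theorem~\ref{th2}}
\label{S}

Let $\omega$ be K\"ahler, $K = X$ smooth, closed and totally real, and
$\varphi = 0$. The pair is regular by Lemma~\ref{regular}. Since $0$ is a
strict subsolution, $X_0 = X$ and $H (x, v) \geq c |v|$. So $\cP$ contains the
zero section. Put $\Omega = \pi^* (\omega|_X) - d \lambda$. As
$\Omega^n = (- d\lambda)^n$, Theorem~\ref{th1}(b) and Stokes' theorem give
\begin{equation}
\label{S10}
 \int_{\cP} \Omega^n = \int_M \omega_u^n = \int_M \omega^n.
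\end{equation}
It is therefore enough to embed $(\cP, \Omega)$ symplectically in $M$, fixing
$X$. As in the toric constructions of \cite{Kaveh}, \cite{WN}, we use
degenerating K\"ahler forms and Moser's method.

Define $Z : TX \to M$ by $Z (x, v) = \exp_x Jv$. It is a diffeomorphism near
the zero section. Let
\[ \cH_X = \{\psi \in C^{\infty} (M) : \omega_{\psi} > 0, \; \psi|_X = 0\}, \]
and for $\psi \in \cH_X$ let $\xi_{\psi}$ be the $1$-form
$\xi_{\psi} (v) = d\psi (Jv)$ on $X$.

\begin{lemma}
\label{sections}
Every smooth $1$-form $\xi$ on $X$ whose graph lies in $\cP$ equals
$\xi_{\psi}$ for some $\psi \in \cH_X$.
\end{lemma}

\begin{proof}
Let $q (Z (x, v)) = \xi (v) + A |v|^2$. For $A$ large, $\omega_q > 0$ in a tube
$\{|v| \leq r\}$. Since $H (x, v) - \xi (v) \geq c |v|$, by \eqref{I40} we may
decrease $r$ so that $q < u$ on $\{|v| = r\}$. By (P4) and Dini's theorem there
is a smooth $\tilde{u} < u$ with $\omega_{\tilde{u}} > 0$, so close to $u$ that
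$q < \tilde{u}$ on $\{|v| = r\}$. On $X$ we have $\tilde{u} < 0 = q$. A
regularized maximum of $q$ and $\tilde{u}$, extended by $\tilde{u}$ outside the
tube, equals $q$ near $X$ and is the required function.
\end{proof}

Let $\cN$ be the convex set of finitely supported probability measures $\nu$ on
$\cH_X$ such that $\int \xi_{\psi} \, d\nu = 0$ and, for each $x \in X$, the
convex hull of $\{\xi_{\psi} (x) : \psi \in \operatorname{supp} \nu\}$ has
nonempty interior. These interiors form an open neighborhood $\cP_{\nu}$ of the
zero section.

Every compact subset of $\cP$ lies in some $\cP_{\nu}$. To see this, note that
a smooth section of $\cP$ passes through any point of $\cP$: multiply a local
section by a cutoff function. By compactness there are finitely many sections
$\xi_1, \ldots, \xi_l$ whose fibrewise convex hulls contain the given set and
the zero section in their interiors. For small $\kappa > 0$,
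$\xi_0 = - \kappa \sum_{j \geq 1} \xi_j$ is also a section of $\cP$. Apply
Lemma~\ref{sections} to $\xi_0, \ldots, \xi_l$, and take weights proportional
to $\kappa^{-1}, 1, \ldots, 1$.

For $\nu \in \cN$ and $\epsilon > 0$ define
\[ \psi_{\nu, \epsilon} = \epsilon \log \int e^{\psi / \epsilon} d\nu (\psi),
   \;\;\;
   \cL_{\nu} (x, v) = \frac{\int \xi_{\psi} (x) \, e^{\xi_{\psi} (v)} d\nu}
                           {\int e^{\xi_{\psi} (v)} d\nu}. \]
By convexity of the logarithm of a sum of exponentials,
$\omega_{\nu, \epsilon} = \omega + dd^c \psi_{\nu, \epsilon}$ is a K\"ahler
form. Also $d \psi_{\nu, \epsilon} = 0$ at every point of $X$. Moser's
argument, applied to the segment from $\omega$ to $\omega_{\nu, \epsilon}$ with
the primitive $d^c \psi_{\nu, \epsilon}$, gives a diffeomorphism
$\Theta_{\nu, \epsilon}$ of $M$ which fixes $X$ pointwise and satisfies
$\Theta_{\nu, \epsilon}^* \omega = \omega_{\nu, \epsilon}$.

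On each fibre, $\cL_{\nu}$ is the gradient of the strictly convex function
$\log \int e^{\xi_{\psi} (v)} d\nu$. As is well known, it is a diffeomorphism
onto the interior of the convex hull of the exponents. So
$\cL_{\nu} : TX \to \cP_{\nu}$ is a diffeomorphism, and it preserves the zero
section.

\begin{lemma}
\label{limit}
Let $Z_{\epsilon} (x, v) = Z (x, \epsilon v)$. As $\epsilon \to 0$,
$Z_{\epsilon}^* \omega_{\nu, \epsilon} \to \cL_{\nu}^* \Omega$ in $C^{\infty}$
on compact subsets of $TX$, uniformly for $\nu$ in any segment of $\cN$.
\end{lemma}

\begin{proof}
The maps $Z_{\epsilon}$ converge smoothly to the projection $\pi : TX \to X$.
Hence $Z_{\epsilon}^* \omega \to \pi^* (\omega|_X)$ and
$Z_{\epsilon}^* d^c \psi \to - \pi^* \xi_{\psi}$. Since $\psi|_X = 0$, we also
have $\epsilon^{-1} \psi \circ Z_{\epsilon} \to \xi_{\psi} (v)$ smoothly.
Therefore
\[ Z_{\epsilon}^* d^c \psi_{\nu, \epsilon}
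   = Z_{\epsilon}^* \, \frac{\int e^{\psi / \epsilon} d^c \psi \, d\nu}
                            {\int e^{\psi / \epsilon} d\nu}
   \to - \cL_{\nu}^* \lambda. \]
Taking the exterior derivative proves the lemma.
\end{proof}

Set $\iota = \Theta_{\nu, \epsilon} \circ Z_{\epsilon} \circ \cL_{\nu}^{-1}
: \cP_{\nu} \to M$. The closed form $\iota^* \omega - \Omega$ pulls back to zero
on $X$. The radial homotopy formula gives it a primitive which vanishes at the
points of $X$. By Lemma~\ref{limit} this primitive tends to zero in
$C^{\infty}_{loc}$ as $\epsilon \to 0$. Let $\vartheta$ be the time one map of
the corresponding Moser flow, where it is defined, and put
$e_{\nu, \epsilon} = \iota \circ \vartheta$. We conclude the following. For
each compact $D \subset \cP_{\nu}$ there is $\epsilon (\nu, D) > 0$ such that,
for $0 < \epsilon \leq \epsilon (\nu, D)$, the map $e_{\nu, \epsilon}$ embeds a
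neighborhood of $D$, fixes $X$, and satisfies
$e_{\nu, \epsilon}^* \omega = \Omega$. If $D \subset \cP_{\nu} \cap \cP_{\nu'}$,
the bound on $\epsilon$ and the neighborhood are uniform on the segment
$[\nu, \nu']$, and the embeddings depend smoothly on the parameters.

To pass to all of $\cP$ we use a standard exhaustion argument; compare
\cite{McDuff}. Let $D_j$ be the closure of $\cP$, dilated fibrewise by
$j / (j+1)$. Since $H$ is continuous, these compact sets exhaust $\cP$, each
lying in the interior of the next. Choose $\nu_j$ with
$D_j \subset \cP_{\nu_j}$, and let $e_j = e_{\nu_j, \epsilon_j}$ with
$\epsilon_j = \epsilon (\nu_j, D_j)$.

Near $D_j$, the maps $e_j$ and $e_{j+1}$ are joined by a path of symplectic
embeddings fixing $X$: first decrease $\epsilon$, then move from $\nu_j$ to
$\nu_{j+1}$, then increase $\epsilon$. The closed $1$-forms which generate this
path vanish on $X$. They are exact near $D_j$, because a neighborhood of $D_j$
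deformation retracts to $X$. Cutting off the Hamiltonians, we obtain a
symplectomorphism $\Gamma_j$ of $M$ with $\Gamma_j \circ e_{j+1} = e_j$ on
$D_j$. The embeddings
\[ \Gamma_1 \circ \cdots \circ \Gamma_{j-1} \circ e_j : D_j \to M \]
thus extend one another. They define a symplectic embedding $e : \cP \to M$
which fixes $X$, and its image has full measure by \eqref{S10}. This proves
Theorem~\ref{th2}.

\section{Estimates for holomorphic sections}
\label{H}

We now assume the hypotheses of Theorem~\ref{th3} and fix a Szeg\H{o} point
$p \in X_0$. Write $P = P_p$, $H = H (p, \cdot)$, $U = \varphi_0 + u$ and
$Q = (\varphi_0 + \varphi)|_X$. By \eqref{I80}, \eqref{P20} and \eqref{E40},
for every $0 < \epsilon \leq 1$ there is $r_{\epsilon} > 0$ such that
\begin{equation}
\label{H10}
 |Q| \leq C |z|^2, \;\;\; |U (z) - H (y)| \leq \epsilon |y| + C |z|^2
 \;\; \mbox{for $|z| \leq r_{\epsilon}$},
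\end{equation}
with $C$ independent of $\epsilon$. To a section $s = f \mathbf{e}^k$ of $L^k$
we associate
\[ F_s (z) = k^{-n/2} f (z / k). \]
Let $PW$ be the Paley-Wiener space of the functions
\begin{equation}
\label{H20}
 F (z) = \int_P e^{- i \xi \cdot z} \gamma (\xi) \, d\xi, \;\;
 \gamma \in L^2 (P),
\end{equation}
with the norm $\|F\|_2$ of $L^2 (\bfR^n)$. We shall show that $PW$ is the limit
of the spaces $H^0 (M, L^k)$. Normal families of entire functions were used for
this purpose in one variable by Lubinsky~\cite{Lub08}.

\begin{lemma}
\label{harnack}
There is $c \in (0, 1)$ such that for all $q \in X$ near $p$, all small $r$ and
all bounded psh functions $V$ on $B_r (q)$,
\[ \sup_{B_{r/8} (q)} V \leq (1 - c) \sup_{B_r (q)} V
   + \frac{c}{|X \cap B_{r/8} (q)|} \int_{X \cap B_{r/8} (q)} V \, dx. \]
\end{lemma}

\begin{proof}
We may assume $\sup_{B_r (q)} V = 0$. The function $b = \sigma + C |z - q|^2$
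is psh, and $0 \leq b \leq C r$ on $B_r (q)$. At any point $p_a \in X$ its
blow-up in the coordinates $\tau_a^{-1}$ is $|y|$ plus a linear function. As in
\eqref{M20}, the $n$-dimensional density of $(dd^c b)^n$ is therefore bounded
below on $X$, and so $(dd^c b)^n \geq C^{-1} dx$ on $X$. The
Chern-Levine-Nirenberg inequality with a psh factor
\cite[Chapter III]{Demailly} gives, after scaling,
\[ r^{-n} \int_{X \cap B_{r/8} (q)} |V| \, dx
   \leq C r^{-2n} \int_{B_{r/4} (q)} |V|. \]
For $z \in B_{r/8} (q)$ we have
$B_{r/4} (q) \subset B_{r/2} (z) \subset B_r (q)$. By the sub-mean value
inequality, the right hand side is at most $- C V (z)$.
\end{proof}

\begin{proposition}
\label{upper}
Let $s_k \in H^0 (M, L^k)$ have bounded norms. Then the functions $F_{s_k}$ are
locally uniformly bounded on $\bfC^n$. If $F_{s_k} \to F$ along a subsequence,
then $F \in PW$ and $m (p) \|F\|_2^2 \leq \liminf \|s_k\|^2$ along it.
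\end{proposition}

\begin{proof}
We may assume $\|s_k\| \leq 1$. Write $s_k = f_k \mathbf{e}^k$ and
$F_k = F_{s_k}$. By \eqref{I60}, $k^{-1} \log |s_k| - \epsilon_k \in \cF$, so
\begin{equation}
\label{H30}
 \log |f_k| \leq k (U + \epsilon_k).
\end{equation}

{\em Step 1: a bound of exponential type.} Choose $C_1$ with
$Q \leq C_1 \fRe (z \cdot z)$ on $X$, where $z \cdot z = \sum z_j^2$. The
function
\[ V = k^{-1} \log (k^{-n/2} |f_k|) - C_1 \fRe (z \cdot z) \]
is psh, and $V \leq C$ on a fixed small ball $B_{r_0}$ by \eqref{H30}. On $X$,
\[ 2 k V^+ \leq k^{-n} |f_k|^2 e^{-2kQ} m + \log^+ (1/m). \]
Hence \eqref{I70} implies
\begin{equation}
\label{H40}
 \int_{X \cap B_r} V^+ dx \leq \frac{C r^n}{k}, \;\;
 \frac{1}{k} \leq r \leq r_0.
\end{equation}
Let
\[ \Lambda = 1 + \sup_{1/k \leq r \leq r_0} \; r^{-1} \sup_{B_r} V^+. \]
We show that $\Lambda$ is bounded independently of $k$. Let
$1/k \leq r \leq r_0 / 2$ and $q \in X \cap B_r$. Apply Lemma~\ref{harnack} to
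$V^+$ on the balls $B_{8^{-j} r} (q)$ successively. With \eqref{H40} we get
\[ V (q) \leq 2 (1 - c)^j \Lambda r + C \, 8^{jn} k^{-1}, \;\; j \geq 0. \]
Choose $j$ with $8^{jn} \leq (k \Lambda r)^{1/2} < 8^{(j+1)n}$. Then
$V (q) \leq C k^{-1} (k \Lambda r)^{\theta}$, where $\theta \in (0, 1)$ depends
only on $c$ and $n$. Lemma~\ref{barrier} now gives, in a fixed ball $B_{r_1}$,
\[ V \leq C \Lambda^{\theta} (k^{-1} + k^{\theta - 1} |z|^{\theta})
          + C (\sigma + |z|^2). \]
Since $k^{-1} + k^{\theta - 1} r^{\theta} \leq 2 r$ for $r \geq 1/k$, it follows
that $\Lambda \leq C \Lambda^{\theta} + C$. So $\Lambda \leq C$, and after
rescaling
\begin{equation}
\label{H50}
 \log |F_k (z)| \leq C \big(1 + |z|^{\theta} + |y| + k^{-1} |z|^2\big),
 \;\; |z| < k r_1.
\end{equation}
Thus the $F_k$ are locally bounded, and any limit $F$ is entire of exponential
type.

Under dilation by $k$, $X$ converges to $\bfR^n$ and $k Q (\cdot / k) \to 0$.
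By \eqref{I70}, the dilates of $k^n \mu$ converge to $m (p) \, dx$ in total
variation on bounded sets of the variable $x$. Therefore
$m (p) \|F\|_2^2 \leq \liminf \|s_k\|^2$. By the Paley-Wiener theorem $F$ has
compact spectrum, and in particular it is bounded on $\bfR^n$.

{\em Step 2: the sharp type.} Fix $x \in \bfR^n$, a unit vector
$y \in \bfR^n$, $\epsilon \in (0,1]$ and
$0 < r < \frac{1}{2} \min \{r_1, r_{\epsilon}\}$. For large $k$ consider the
subharmonic function
\[ G_k (\zeta) = \log |F_k (x + \zeta y)| - (H (y) + \epsilon) \fIm \zeta
   - C_2 \fRe \big[ (1 - i \zeta)^{\theta} + k^{-1} \zeta^2 \big] \]
on the half disc $\{\fIm \zeta \geq 0, \, |\zeta| \leq k r\}$. There
$\fRe (1 - i \zeta)^{\theta} \geq \cos (\theta \pi / 2) |1 - i\zeta|^{\theta}$.
By \eqref{H50} we can fix $C_2$, independent of $k$, $r$ and $\epsilon$, so
that $G_k \leq 0$ on the diameter. On the semicircle, \eqref{H30} and
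\eqref{H10} give $G_k \leq k (C r^2 + \epsilon_k)$. At a fixed $\zeta$ the
harmonic measure of the semicircle is at most $C \fIm \zeta / (kr)$ for large
$k$. Hence
\[ \limsup_{k \to \infty} G_k (\zeta) \leq C r \fIm \zeta. \]
Letting $r \to 0$ and then $\epsilon \to 0$, we obtain
\[ \log |F (x + \zeta y)| \leq H (y) \fIm \zeta + C_2 |1 - i \zeta|^{\theta},
   \;\; \fIm \zeta \geq 0. \]
As $\theta < 1$, the Phragm\'en-Lindel\"of principle shows that
$|F (x + iy)| \leq e^{H (y)} \sup_{\bfR^n} |F|$ on $\bfC^n$. By the
Paley-Wiener-Schwartz theorem, $F \in PW$.
\end{proof}

\begin{proposition}
\label{lower}
Let $F$ be given by \eqref{H20} with $\gamma \in C_c^{\infty} (P)$. There are
$s_k \in H^0 (M, L^k)$ such that $F_{s_k} \to F$ locally uniformly and
$\|s_k\|^2 \to m (p) \|F\|_2^2$.
\end{proposition}

\begin{proof}
Since the support of $\gamma$ is compact in $P$, there is $c \in (0, 1)$ with
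\[ |F (z)| \leq C (1 + |z|)^{-n} e^{H (y) - 2 c |y|}. \]
Let $f_k (z) = k^{n/2} F (kz) e^{- A k z \cdot z}$, where $A - 1$ is the
constant in \eqref{H10}. Fix $r \leq r_c$ with $2 A r \leq c$. In $B_r$,
\[ H (y) - 2 c |y| - A \fRe (z \cdot z) \leq H (y) - c |y| - A |z|^2
   \leq U - |z|^2, \]
and therefore
\begin{equation}
\label{H60}
 |f_k \mathbf{e}^k| \, e^{- k u}
  \leq C k^{n/2} (1 + k |z|)^{-n} e^{- k |z|^2}.
\end{equation}
Let $\chi$ be a cutoff function in $B_r$, equal to $1$ on $B_{r/2}$, and
$\alpha_k = \bpartial (\chi f_k \mathbf{e}^k)$. Then
$|\alpha_k| e^{-ku} \leq C k^{n/2} e^{- k r^2 / 4}$.

By (P4) choose a smooth $\tilde{u}$ with $\omega_{\tilde{u}} > 0$ and
$|\tilde{u} - u| \leq r^2 / 16$. For large $k$, H\"ormander's theorem
\cite[Chapter VIII]{Demailly} gives a smooth section $t_k$ with
$\bpartial t_k = \alpha_k$ and
\[ \int_M |t_k|^2 e^{- 2 k \tilde{u}} \omega^n
   \leq C \int_M |\alpha_k|^2 e^{- 2 k \tilde{u}} \omega^n. \]
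On a ball $B$ of radius $1/k$ the weights vary by a bounded factor, and the
value of a smooth function $t$ at the center is at most
$C (k^n \|t\|_{L^2 (B)} + k^{-1} \sup_B |\bpartial t|)$. Hence
\begin{equation}
\label{H70}
 \sup_M |t_k| e^{- k u} \leq C k^{2n} e^{- k r^2 / 8}.
\end{equation}

The section $s_k = \chi f_k \mathbf{e}^k - t_k$ is holomorphic, and
$F_{s_k} \to F$ by \eqref{H70} and \eqref{H10}. Since $u \leq \varphi$ on $K$,
\eqref{H70} also gives $\|t_k\| \to 0$. By \eqref{H60}, the integrand of
$\int_X |\chi f_k|^2 e^{-2kQ} d\mu$ is at most $C k^n (1 + k |x|)^{-2n}$.
Summing over dyadic annuli and using the first condition in \eqref{I70}, we may
replace $d\mu$ by $m (p) \, dx$ with an error $o (1)$. After rescaling,
dominated convergence shows that the integral tends to $m (p) \|F\|_2^2$.
\end{proof}

\section{Christoffel functions and universality}
\label{U}

\begin{proof}[Proof of Theorem~\ref{th3}]
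The right hand side $\cK (z, z')$ of \eqref{I90} is the reproducing kernel of
$PW$. Let $\cK_k (z, z') = k^{-n} K_k (z/k, z'/k)$. Then
\[ \cK_k (z', z') = \max \{|F_s (z')|^2 : s \in H^0 (M, L^k), \;
   \|s\| \leq 1\}. \]
By Proposition~\ref{upper} these functions are locally uniformly bounded, and
$\limsup m (p) \cK_k (z', z') \leq \cK (z', z')$. The functions in
Proposition~\ref{lower} are dense in $PW$, so
$\liminf m (p) \cK_k (z', z') \geq \cK (z', z')$. This proves \eqref{I90} on
the diagonal.

Now fix $z'$. We have $\cK_k (\cdot, z') = F_{s_k}$ for a section with
$\|s_k\|^2 = \cK_k (z', z')$. By Proposition~\ref{upper}, any subsequential
limit $F$ of $m (p) \cK_k (\cdot, z')$ lies in $PW$ and satisfies
$\|F\|_2^2 \leq \cK (z', z') = F (z')$. Hence
\[ \|F - \cK (\cdot, z')\|_2^2 = \|F\|_2^2 - 2 F (z') + \cK (z', z') \leq 0. \]
So $m (p) \cK_k \to \cK$ pointwise. The kernels are locally bounded and
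holomorphic in $(z, \bar{z}')$, so the convergence is locally uniform.

Finally, suppose that $\mu$ has a continuous positive density near $p$, and let
$a_k \to 0$. At step $k$ use the coordinates $\tau_{a_k}^{-1}$ and a frame
normalized by \eqref{I80} at $p_{a_k}$. Because \eqref{E40} holds in a full
neighborhood of $p$, \eqref{H10} remains true for large $k$, with the same $H$
and with $r_{\epsilon}$ independent of $k$. Lemmas~\ref{barrier} and
\ref{harnack} hold with uniform constants. The densities in these coordinates
are uniformly bounded above and below, and their dilates tend to $m (p)$
locally uniformly. The proofs above therefore apply without change, and give
$(2\pi/k)^n m (p) \rho_k (p_{a_k}) \to \vol (P_p)$. As $m$ and $\vol (P_x)$ are
continuous, this is the asserted uniform convergence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Take $M = \bfP^n$ and $L = \mathcal{O} (1)$ with its standard frame over
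$\bfC^n$. Let $\varphi_0 = \frac{1}{2} \log (1 + |z|^2)$ and
$\varphi = - \varphi_0$, and let $X$ be the interior of $K$ in $\bfR^n$. Then
$H^0 (M, L^k)$ is the space of polynomials of degree at most $k$ with the norm
of $L^2 (\mu)$, and $u = V_K - \varphi_0$ on $\bfC^n$. The pair $(K, \varphi)$
is regular by Lemma~\ref{regular}(b). If $K \subset [-R, R]^n$, then
\[ V_K (z) \geq \max_j V_{[-R, R]} (z_j) \geq c |y| \]
near $K$, so $X_0 = X$. The $y$-derivatives of $\varphi_0$ vanish on $\bfR^n$.
Hence \eqref{I80} holds at each point of $X$, and $H$ is the normal derivative
of $V_K$. It is even in $y$ because $V_K (\bar{z}) = V_K (z)$. The corollary now
follows from Theorems~\ref{th1} and \ref{th3}.
\end{proof}

\begin{remark}
Suppose in Theorem~\ref{th3} that $\log m \in L^1_{loc} (X)$ and that
$\omega_u^n$ is carried by $X$, as happens when $K = X$. The total mass of
$(2\pi/k)^n \rho_k \, \mu$ is $(2\pi/k)^n \dim H^0 (M, L^k)$, which tends to
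$\int_M \omega^n / n!$. By Theorem~\ref{th1}(b), the almost everywhere limit on
$X_0$ has this same mass. Scheff\'e's lemma then shows that
$(2\pi/k)^n \rho_k \, \mu \to \omega_u^n / n!$ in total variation, which
strengthens the weak convergence of \cite{BBWN} in this setting.
\end{remark}

\end{document}
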